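\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}[theo]{Question}
\newtheorem*{introCT}{Theorem \ref{thm:CT}}
\newtheorem*{introTame}{Theorem \ref{thm:tame}}
\newtheorem*{introQC}{Corollary \ref{cor:qc}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{guide}{Guide for the reader}

\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\cut}{cut}

\title{Cannon--Thurston maps for subgroups of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

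\begin{document}
\maketitle

\begin{abstract}
For a hyperbolic free-by-cyclic group of lamination depth one, we prove that every finitely generated subgroup has a Cannon--Thurston map. This covers all irreducible monodromies, and the reducible ones assembled from them along invariant free splittings. The proof rests on a geometric tameness theorem that holds in every depth: the convex core of a finitely generated subgroup is coarsely a finite union of periodic rays, each running in the canonical subgroup that supports a minimal attracting lamination.
\end{abstract}

\section{Introduction}

An automorphism $\Phi$ of a finitely generated nonabelian free group $\F$, with outer class $\phi$, determines the \emph{free-by-cyclic} group
\[ \G=\F\rtimes_\phi\Z=\langle \F,t\mid tgt^{-1}=\Phi(g)\text{ for }g\in\F\rangle. \]
Suppose that $\G$ is hyperbolic, or equivalently that $\phi$ is atoroidal \cite{Bri}. Every finitely generated subgroup $H\le\G$ is then hyperbolic too \cite{FH,Ger}, but its geometry may be very different from that of $\G$. The fibre $\F$ is exponentially distorted, and the hyperbolic hydra of Brady--Dison--Riley \cite{BDR} have subgroups with Ackermannian distortion. One can still ask whether $H$ has a \emph{Cannon--Thurston map}, that is, whether the inclusion extends continuously to a map $\partial H\to\partial\G$.

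Mitra posed this question for arbitrary pairs of hyperbolic groups, and Baker--Riley found a counterexample \cite{BR13}. Inside $\G$, the answer is known to be positive for several special families. It is immediate for quasiconvex subgroups. Mitra proved it for fibres \cite{Mit1} and, more generally, for vertex groups of splittings with undistorted edge groups in the vertex groups \cite{Mit2}; see \cite{KS} for extensions. Baker--Riley proved it for the hydra subgroups \cite{BR20}. Each of these results starts from an explicit description of the subgroup. We know of no hyperbolic $\G$ for which the literature answers the question for all finitely generated subgroups.

Our approach goes through the attracting laminations of Bestvina--Feighn--Handel \cite{BFH00}. The $\phi$-orbits of these laminations form a finite poset $\mathcal L^+_\phi$ under inclusion, and the size of its longest chain is the \emph{depth}. Dowdall--Guerch--Gupta--Mutanguha--Uyanik \cite{DGGMU} recently realised this poset inside the group. They attach to each orbit $[\Lambda]$ a canonical system $\mathcal H[\Lambda]$ of free-by-cyclic subgroups of $\G$, and they prove that the depth depends only on the commensurability class of $\G$. We use their correspondence to locate the distortion of an arbitrary subgroup.

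\begin{introCT}
Let $\G$ be a hyperbolic free-by-cyclic group of depth one. Then every finitely generated subgroup of $\G$ has a Cannon--Thurston map.
\end{introCT}

Depth one means that no attracting lamination properly contains another. This holds for every irreducible atoroidal $\phi$. It persists when one adjoins generators $a$ with $\Phi(a)=au$, where $u$ is a word in the earlier generators, which is the kind of extension that produces the distortion in \cite{BDR}. We do not settle the question in depth two or more.

To handle all subgroups at once we need to know what they look like. Here we obtain an answer with no assumption on the depth. A \emph{degenerate pair} for $H$ consists of an infinite finitely generated subgroup $B\le H$ and an element $s$ of the ambient group such that $sBs^{-1}\le B$ and no positive power of $s$ lies in $H$. For example, $(\F,t)$ and $(\F,t^{-1})$ are degenerate pairs for $\F$. A \emph{minimal support} is a subgroup representing a class in $\mathcal H[\Lambda]$, where $[\Lambda]$ is minimal in $\mathcal L^+_\phi$. There are finitely many minimal supports up to conjugacy.

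\begin{introTame}
Let $\G$ be a hyperbolic free-by-cyclic group and $H\le\G$ an infinite finitely generated subgroup. There are degenerate pairs $(B_1,s_1),\dots,(B_k,s_k)$ for $H$, with $k\ge0$, such that the convex hull of the limit set of $H$ is at finite Hausdorff distance from
\[ H\cup\bigcup_{i=1}^k\bigcup_{n\ge0}Hs_i^n. \]
Moreover, each $\langle B_i,s_i\rangle$ is a finite index subgroup of a minimal support.
\end{introTame}

Linton \cite[\S1.1]{Lin1} characterised the locally quasiconvex mapping tori of free groups, and raised the problem of deciding which individual subgroups of a hyperbolic mapping torus are quasiconvex. Theorem~\ref{thm:tame} solves this problem for all groups that are virtually free-by-cyclic, even with a kernel of infinite rank. This class contains the one-relator groups with torsion \cite{KL}.

\begin{introQC}
Let $\Gamma$ be a hyperbolic group with a finite index subgroup that is an extension of a free group, of any rank, by $\Z$. A finitely generated subgroup of $\Gamma$ is quasiconvex if and only if it has no degenerate pair.
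\end{introQC}

For fully irreducible monodromy, Abdenbi--Wise \cite[Problem~1.5]{AW} and Linton \cite[\S1.1]{Lin1} ask whether a distorted subgroup must be the base of a splitting of a finite index subgroup as an ascending HNN extension. In that case the only minimal support is $\G$, so each $B_i$ is such a base. We do not claim that $H=B_i$. For reducible monodromy, no conjectural description of the distorted subgroups is given there.

\subsection{Comparison with the 3-manifold setting}

Let $N$ be a closed hyperbolic $3$-manifold and $H\le\pi_1N$ a finitely generated subgroup. By the tameness theorem \cite{Agol,CG}, the convex core of the associated cover is a compact set together with finitely many degenerate ends. Surfaces of bounded area exit each of these ends, as in the work of Thurston and Bonahon \cite{Bon}. The covering theorem \cite{Can} compares two such surfaces that project close to each other in $N$, and concludes that the end is periodic. Hence a distorted $H$ is a virtual fibre, and its boundary map is the one constructed by Cannon and Thurston \cite{CT}. Mj later proved that such maps exist for all finitely generated Kleinian groups \cite{Mj}.

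Three things change for free-by-cyclic groups. There is no Gauss--Bonnet theorem to bound the size of a graph in terms of its rank. The inclusion $sBs^{-1}\le B$ can be proper. Finally, an end may fill out only a small subgroup of $\G$, and the rest of $\G$ can supply shortcuts between distant points of it. These shortcuts are the source of the distortion in \cite{BDR}.

\subsection{Sketch of the main ideas}

We study $H$ through the normal subgroup $K=H\cap\F$, which usually has infinite rank. Its limit set spans a subtree in each coset of $\F$, and right multiplication by a power of $t$ moves these subtrees to one another with bounded error. A long unbranched arc persists under this flow and keeps growing, so the number of such arcs is controlled by rank. Call a segment \emph{thick} if it contains no long unbranched piece.

We organise the expanding segments into a directed graph, the \emph{flow graph}, which is a finite model of the minimal laminations. It recalls the semiflow of Dowdall--Kapovich--Leininger \cite{DKL}. The stabilisers of its components are free-by-cyclic, echoing the passage from laminations to subgroups in \cite{DGGMU}. Thickness propagates along the flow graph except where a long arc is born. Since the graph carries a conserved flux, the thick set of a finitely generated subgroup of $\F$ has boundary at most linear in its rank (Proposition~\ref{prop:flux}). This is our substitute for Gauss--Bonnet. The case of zero boundary is in the spirit of the analogues of the Scott--Swarup theorem in \cite{BFH97,Mit3}.

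As in Feighn--Handel \cite{FH}, the group $K$ is exhausted by subgroups whose rank grows linearly. Averaging over them yields cuts of bounded size that exit the thick part of the convex core of $H$. A pigeonhole argument modelled on the covering theorem then shows that the ends are periodic.

To obtain Cannon--Thurston maps we use the central dichotomy of \cite{DGGMU}: either $\phi$ preserves a free splitting, or every proper invariant malnormal system misses a lamination. In depth one, the second alternative forces irreducibility. The convex hull is then a tree of hyperbolic spaces, and Mitra's theorem applies. The first alternative allows an induction on rank.

\begin{guide}
When $\phi$ is irreducible, every free-by-cyclic subgroup has finite index. A reader interested only in that case can skip \S\ref{sec:minimal}, \S\ref{sec:cyclic} and Appendix~\ref{app}.
\end{guide}

\subsubsection*{Further directions}
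Our induction has no step that passes from a lamination to a larger one. This leaves the following open.

\begin{ques}
Does every finitely generated subgroup of a hyperbolic free-by-cyclic group of depth at least two have a Cannon--Thurston map?
\end{ques}

\section{Preliminaries}

\subsection{Hulls and Cannon--Thurston maps}

Let $G$ be a hyperbolic group with a fixed Cayley graph and word metric $d_G$, and put $\overline G=G\cup\partial G$. For an infinite subgroup $H$, we write $\Lim(H)\subseteq\partial G$ for the limit set and $\Hull(H)$ for the union of the geodesic lines with both endpoints in $\Lim(H)$. The hull is quasiconvex, and $H$ is quasiconvex exactly when $\Hull(H)$ lies in a bounded neighbourhood of $H$. If $H$ is not virtually cyclic, then $\Lim(H)$ has no proper nonempty closed $H$-invariant subset.

\begin{lem}\label{lem:pair}
If $(B,s)$ is a degenerate pair for $H$, then the points $s^n$, $n\ge0$, lie in a bounded neighbourhood of $\Hull(H)$, and $d_G(s^n,H)\to\infty$. In particular, $H$ is not quasiconvex.
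\end{lem}

\begin{proof}
We have $s^n\Hull(B)=\Hull(s^nBs^{-n})\subseteq\Hull(H)$. The cosets $Hs^n$ are distinct vertices of a locally finite Schreier graph.
\end{proof}

\begin{lem}\label{lem:connected}
Let $H\le G$ be infinite and finitely generated, and suppose $d_G(g_n,H)\to\infty$. If $g_n^{-1}\Lim(H)$ converges to $Z$ in the Hausdorff topology, then $Z$ is connected.
\end{lem}

\begin{proof}
Choose a connected subgraph $\Gamma$ of the Cayley graph at finite Hausdorff distance from $H$. After passing to a subsequence, the continua $g_n^{-1}(\Gamma\cup\Lim(H))$ converge to a continuum $Z'$ with $Z\subseteq Z'\subseteq\partial G$. A point $z\in Z'\setminus Z$ would be a limit of elements $x_n\in g_n^{-1}H$. By the convergence property, along a subsequence we have $x_n\zeta\to z$ for all but at most one $\zeta\in\partial G$. Taking $\zeta\in\Lim(H)$ shows that $z\in Z$. So $Z=Z'$.
\end{proof}

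Suppose that $H\le G$ is itself hyperbolic. For $\xi\in\partial H$, let $C(\xi)\subseteq\partial G$ be the set of limits in $\overline G$ of sequences that converge to $\xi$ in $\overline H$.

\begin{lem}\label{lem:cluster}
If $C(\xi)$ is countable for every $\xi\in\partial H$, then $H$ has a Cannon--Thurston map.
\end{lem}

\begin{proof}
Let $V_k\subseteq H$ consist of the points whose Gromov product with $\xi$ is at least $k$. The geodesics of $H$ between points of $V_k$ form a connected subgraph with vertices in $V_{k-c}$, for a constant $c$. Map it to the Cayley graph of $G$, sending each generator to a fixed path, and take the closure. These closures are nested continua with intersection $C(\xi)$. So $C(\xi)$ is a countable continuum, hence a point. By a diagonal argument, the resulting extension $\overline H\to\overline G$ is continuous.
\end{proof}

\begin{theo}[Mitra \cite{Mit2}]\label{thm:mitra}
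Let $X$ be a tree of uniformly hyperbolic graphs. Suppose that the edge spaces are uniformly quasi-isometrically embedded in the adjacent vertex spaces, and that the vertex spaces are uniformly properly embedded in $X$. If $X$ is hyperbolic, then the inclusion of any vertex space extends continuously to the Gromov boundaries.
\end{theo}

\subsection{Free-by-cyclic groups and their subgroups}

From now on $\G=\F\rtimes_\phi\Z$ is hyperbolic, and $\pi\colon\G\to\Z$ is the projection with $\pi(t)=1$. A \emph{sub-mapping torus} is a subgroup $M$ such that $M\cap\F$ is nontrivial and finitely generated, and $\pi(M)\ne0$. We use the following results.

\begin{enumerate}
\item[(P1)] Finitely generated subgroups of $\G$ are finitely presented \cite{FH} and hyperbolic \cite{Ger}.
\item[(P2)] Fix a basis of $\F$. There is $m\ge1$ with $\max\{|\Phi^m(g)|,|\Phi^{-m}(g)|\}\ge4|g|$ for all $g\in\F$. This holds with some factor greater than $1$ by \cite{Bri}, and we replace $m$ by a multiple.
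\item[(P3)] There is a Cannon--Thurston map $\iota\colon\partial\F\to\partial\G$ \cite{Mit1}. It is equivariant for the action of $\G$ on $\partial\F$ induced by conjugation.
\item[(P4)] If $\phi$ is irreducible, then every noncyclic finitely generated subgroup of Euler characteristic zero has finite index in $\G$ \cite[Theorem~4.3]{Mut}. It follows that every finitely generated subgroup of infinite index is locally quasiconvex \cite[Corollary~1.2]{Lin1}.
\item[(P5)] Let $P,B\le\F$ be finitely generated. The groups $P\cap xBx^{-1}$ are finitely generated, and are nontrivial for only finitely many double cosets $PxB$. The sum of $\rk(P\cap xBx^{-1})-1$ over these double cosets is at most $2\rk(P)\rk(B)$ \cite{Neu}. An automorphism of $\F$ that maps $P$ into itself maps it onto itself \cite[Lemma~6.0.6]{BFH00}.
\end{enumerate}

Two finitely generated subgroups of $\G$ need not have finitely generated intersection. The next proposition, proved in Appendix~\ref{app}, says that sub-mapping tori behave better.

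\begin{prop}\label{prop:intersect}
Let $H\le\G$ be finitely generated and let $M\le\G$ be a sub-mapping torus. Then:
\begin{enumerate}
\item $H\cap M$ is finitely generated; and
\item the right action of $M$ on $H\backslash\G$ has only finitely many finite orbits.
\end{enumerate}
\end{prop}

\subsection{Attracting laminations and their supports}

A \emph{line} is an $\F$-orbit of unordered pairs of distinct points of $\partial\F$. A finitely generated subgroup $A\le\F$ \emph{carries} the lines with both endpoints in $\partial A$; these form a closed set. An \emph{invariant system} is a finite $\phi$-invariant set of conjugacy classes of nontrivial finitely generated subgroups of $\F$ that is malnormal. That is, its representatives are malnormal, and distinct representatives intersect trivially. The nontrivial intersections between representatives of two invariant systems form a third, their \emph{meet}.

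Attracting laminations are certain closed sets of lines \cite[\S3.1]{BFH00}. We need only the properties below. Since $\phi$ is atoroidal, no nontrivial conjugacy class grows polynomially, and the results of \cite{DGGMU} take the following form.

\begin{theo}[{\cite[\S\S3.1--3.2 and Proposition~4.3]{DGGMU}}]\label{thm:source}\leavevmode
\begin{enumerate}
\item A closed $\phi$-invariant set of lines that contains the axis of a nontrivial element contains an attracting lamination.
\item Each $[\Lambda]\in\mathcal L^+_\phi$ has a \emph{supporting system} $\mathcal S[\Lambda]$. It is an invariant system that carries exactly the lamination orbits contained in $[\Lambda]$, and none of its proper free factor systems carries all of them.
\item If $\phi$ preserves no free splitting of $\F$, then $\{[\F]\}$ is the only invariant system that carries every attracting lamination.
\end{enumerate}
\end{theo}

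The system $\mathcal H[\Lambda]$ consists of the classes of the normalisers $N_\G(A)$ for $[A]\in\mathcal S[\Lambda]$. Each normaliser is the mapping torus of the first return map of $\phi$ on $A$. The collection of these systems does not depend on the fibration \cite[Theorem~6.3]{DGGMU}.

\section{Subgroups associated to minimal laminations}\label{sec:minimal}

\begin{lem}\label{lem:irred}
If $[\Lambda]$ is minimal and $[A]\in\mathcal S[\Lambda]$, then the first return map of $\phi$ on $A$ is irreducible.
\end{lem}

\begin{proof}
Otherwise it preserves a nonempty proper free factor system of $A$. The $\phi$-translates of that system form a nonempty $\phi$-invariant proper free factor system of $\mathcal S[\Lambda]$. This carries a lamination orbit by Theorem~\ref{thm:source}(1), and the orbit can only be $[\Lambda]$. That contradicts Theorem~\ref{thm:source}(2).
\end{proof}

\begin{lem}\label{lem:contains}
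Every sub-mapping torus $M$ contains a finite index subgroup of a minimal support.
\end{lem}

\begin{proof}
The conjugacy class of $P=M\cap\F$ is $\phi$-periodic, so the lines carried by its iterates form a closed invariant set. By Theorem~\ref{thm:source}(1), this set contains a minimal orbit $[\Lambda]$. Thus $P$ carries a line that $\mathcal S[\Lambda]$ also carries. Finitely generated subgroups of $\F$ whose boundaries meet have nontrivial intersection, so $P\cap A\ne1$ for some $A$ with $[A]\in\mathcal S[\Lambda]$.

By (P5), such subgroups $A$ fall into finitely many $P$-conjugacy classes, and $M$ permutes these classes. So $M\cap N_\G(A)$ is not contained in $\F$. It meets $\F$ in $P\cap A$, and hence is a sub-mapping torus. It has finite index in $N_\G(A)$ by Lemma~\ref{lem:irred} and (P4).
\end{proof}

\begin{prop}\label{prop:depthone}
If $\phi$ has depth one and preserves no free splitting, then $\phi$ is irreducible.
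\end{prop}

\begin{proof}
All lamination orbits are minimal. The meet of the supporting systems of two distinct orbits therefore carries no lamination, and so is empty by Theorem~\ref{thm:source}(1). Hence the union of all the supporting systems is an invariant system. It carries every attracting lamination, so it is $\{[\F]\}$ by Theorem~\ref{thm:source}(3). Now apply Lemma~\ref{lem:irred}.
\end{proof}

\section{A flux inequality for subgroups of the fibre}

For $j\in\Z$, let $T_j$ be the tree with vertex set $\pi^{-1}(j)$ and edges $\{g,gx\}$, where $x$ runs over the basis of $\F$. We call $j$ the \emph{level} of $T_j$ and write $d$ for its metric. The group $\G$ acts freely on $T=\bigsqcup_jT_j$ by left multiplication. Right multiplication by $t^{-j}$ identifies $\partial T_j$ with $\partial\F$, and the induced action of $\G$ on $\partial\F$ is the one in (P3).

With $m$ as in (P2), put $f(g)=gt^m$. This map commutes with the action, sends $T_j$ to $T_{j+m}$, and induces the identity on $\partial\F$. For vertices $x,y$ of one level,
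\begin{equation}\label{eq:flare}
\max\{d(fx,fy),\,d(f^{-1}x,f^{-1}y)\}\ge4\,d(x,y).
\end{equation}
Choose an integer $\lambda\ge4$ such that $f^{\pm1}$ are $\lambda$-Lipschitz on each level. By stability of quasigeodesics, there is an integer $\kappa\ge1$ such that $f^{\pm1}$ sends the median of any three vertices or ends to within $\kappa$ of the median of their images. In particular, it sends each vertex of $[x,y]$ to within $\kappa$ of $[f^{\pm1}x,f^{\pm1}y]$. Set
\[ L_0=(\lambda+1)\kappa,\qquad L_1=\lambda(L_0+1)+2\kappa,\qquad L=L_1+1. \]

For a closed set $S\subseteq\partial\F$, let $T_j(S)$ be the union of the geodesics in $T_j$ with both ends in $S$, and let $T(S)=\bigsqcup_jT_j(S)$. A \emph{branch point} is a vertex of valence at least three in $T(S)$. An \emph{arc} is a segment joining two branch points with no branch point in its interior. If $B\le\F$ is nontrivial and finitely generated, then $T_j(\partial B)$ is the minimal $B$-subtree of $T_j$. It has at most $2\rk B$ orbits of branch points and at most $3\rk B$ orbits of arcs.

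\subsection{Long arcs persist}

\begin{lem}\label{lem:arcs}
Let $B\le\F$ be nontrivial and finitely generated, and let $\ell\ge L_0$. Then $T(\partial B)$ has at most $6m\rk B$ orbits under $B$ of arcs of length $\ell$.
\end{lem}

\begin{proof}
An arc $\alpha=[x,y]$ at level $j$ cuts $\partial B$ into closed sets $S_x$ and $S_y$, each with at least two points. It is the bridge between the disjoint subtrees $T_j(S_x)$ and $T_j(S_y)$. Conversely, at any level where the subtrees spanned by $S_x$ and $S_y$ are disjoint, their bridge is an arc.

Suppose $|\alpha|\ge L_0$ and let $\eps=\pm1$. The map $f^{-\eps}$ sends $T_{j+\eps m}(S_x)$ into the $\kappa$-neighbourhood of $T_j(S_x)$, and likewise for $S_y$. As $|\alpha|>2\kappa$, the two subtrees at level $j+\eps m$ are disjoint. Let $\alpha^\eps=[x',y']$ be their bridge. The segment $[f^{-\eps}x',f^{-\eps}y']$ passes within $\kappa$ of both $x$ and $y$. So $f^\eps x$ and $f^\eps y$ lie within $\lambda\kappa+\kappa=L_0$ of $\alpha^\eps$, and
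\[ |\alpha^\eps|\ge d(f^\eps x,f^\eps y)-2L_0. \]
By \eqref{eq:flare}, $|\alpha^\eps|\ge2|\alpha|$ for some $\eps$. We say that $\alpha$ \emph{grows in direction $\eps$}. Since $(\alpha^\eps)^{-\eps}=\alpha$ is shorter than $\alpha^\eps$, the arc $\alpha^\eps$ grows in the same direction.

Take finitely many arcs of length $\ell$ in distinct $B$-orbits, all growing in direction $\eps$, at levels congruent modulo $m$. By iterating $\alpha\mapsto\alpha^\eps$ we can move them to a single level. They stay in distinct orbits, because the operation is equivariant and reversible, and each application increases length. So there are at most $3\rk B$ of them. Sum over the two directions and the $m$ residues.
\end{proof}

\subsection{The flow graph}

A \emph{signed segment} is a segment $\sigma=[x,y]\subset T$ of length $L$, together with a sign $\eps$ such that $d(f^\eps x,f^\eps y)\ge4L$. By \eqref{eq:flare}, every segment of length $L$ admits a sign. The \emph{successors} of $\sigma$ are the subsegments of $[f^\eps x,f^\eps y]$ that have length $L$ and lie at distance at least $L$ from both ends. We give them the sign $\eps$. This is allowed by \eqref{eq:flare}, since $f^{-\eps}$ sends the endpoints of a successor to points at distance at most $L+2\kappa<4L$.

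Join each signed segment to its successors by directed edges. The result is a locally finite graph on which the torsion-free group $\G$ acts freely. The quotient is a finite directed graph in which every vertex has an outgoing edge. A strongly connected component of the quotient is \emph{terminal} if no edge leaves it.

\begin{defi}
The \emph{flow graph} $\D$ is the preimage of the union of the terminal strongly connected components.
\end{defi}

Thus $\D$ is closed under taking successors, and every signed segment has an iterated successor in $\D$. Every edge of $\G\backslash\D$ lies on a directed cycle. When we speak of components of $\D$, we ignore directions.

\begin{lem}\label{lem:stab}
The stabiliser $M$ of a component $\Delta$ of $\D$ is a sub-mapping torus. It acts freely and cocompactly on $\Delta$.
\end{lem}

\begin{proof}
The second statement holds because $\G$ acts freely and cocompactly on $\D$. Call two vertices of $\D$ \emph{related} if they have a common successor, and call the classes of the equivalence relation this generates \emph{slices}. A slice lies in a single level, and there are finitely many orbits of slices. The stabiliser of a slice lies in $\F$. It is finitely generated, since it acts freely and cocompactly on the connected, locally finite graph given by the relation.

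Let $[x,y]$ and $[x',y']$ be two successors of one vertex, with $d(x,x')=d(y,y')=1$. Remove length $L+\lambda$ from each end of $[f^\eps x,f^\eps y]$. What remains has length at least $2L-2\lambda\ge L$, and its subsegments of length $L$ are successors of both. So all successors of a vertex lie in one slice. Hence there is an equivariant map $\nu$ that sends a slice to the slice containing the successors of all its members.

Every vertex of $\D$ has a predecessor in $\D$, so $\nu$ is onto. Some power $\nu^k$ therefore preserves each orbit of slices. If $\nu^kc=gc$ and $P$ is the stabiliser of $c$, then $P\le gPg^{-1}$, and equality holds by (P5). So $\nu^k$ is injective on each orbit, and $\nu$ is a bijection. Taking $c\subset\Delta$, we see that the vertex set of $\Delta$ is the union of the slices $\nu^nc$, $n\in\Z$. These lie at distinct levels. Thus $M\cap\F=P$ and $g\in M\setminus\F$.

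Suppose that $P$ is trivial. Then the slices of $\Delta$ are finite, and we can choose one for which the union of its segments has the largest diameter $D\ge L$. For a vertex $a$ of this union, $f^\eps a$ is within $L+\kappa$ of a segment in the next slice, and $f^{-\eps}a$ is within $\kappa$ of a segment in the previous slice. Now \eqref{eq:flare} gives $4D\le D+2L+2\kappa$. This is impossible, since $2\kappa<L\le D$.
\end{proof}

\subsection{Thick sets have small boundary}

A segment is \emph{thick} for a closed set $S\subseteq\partial\F$ if it lies in $T(S)$ and each of its subsegments of length $L_0$ contains a branch point of $T(S)$.

\begin{lem}\label{lem:inherit}
Let $\tau$ be a successor of a signed segment that is thick for $S$. Then either $\tau$ is thick for $S$, or $\tau$ meets an arc of $T(S)$ whose length lies in $[L_0,L_1]$.
\end{lem}

\begin{proof}
Let $[x,y]$ be the thick segment, and extend it to a geodesic with ends $\xi,\eta\in S$. List its branch points $v_1,\dots,v_k$ in order. Consecutive ones are at most $L_0+1$ apart, and $v_1,v_k$ are within $L_0$ of $x,y$ respectively. Each $v_i$ is the median of $\xi$, $\eta$ and some $\zeta_i\in S$. Let $v_i'$ be the median of the same three ends in the level of $\tau$. It is a branch point on the geodesic from $\xi$ to $\eta$, within $\kappa$ of $f^\eps v_i$.

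Thus $d(v_i',v_{i+1}')\le L_1$, and $v_1',v_k'$ are at distance less than $L$ from $f^\eps x,f^\eps y$. It follows that $\tau\subseteq[v_1',v_k']\subseteq T(S)$. A subsegment of $\tau$ of length $L_0$ with no branch point lies in some $[v_i',v_{i+1}']$, and hence in an arc of length at most $L_1$.
\end{proof}

For a set $Q$ of vertices of a graph, write $\cut(Q)$ for the set of edges with exactly one endpoint in $Q$. Given $B\le\F$ and $N\ge0$, let $Q(B,N)$ be the set of vertices of $B\backslash\D$ that are thick for $\partial B$ and have level in $[-N,N]$.

\begin{prop}\label{prop:flux}
There is a constant $C_0$ such that, for all nontrivial finitely generated $B\le\F$ and all $N$, the set $Q(B,N)$ is finite and
\[ |\cut Q(B,N)|\le C_0\rk B. \]
\end{prop}

\begin{proof}
All implied constants are independent of $B$ and $N$. A thick segment contains a branch point, so $Q=Q(B,N)$ has $O(\rk B)$ vertices at each level. Consider an edge directed out of $Q$. If it ends at a level outside $[-N,N]$, then it starts at one of at most $2m$ levels. Otherwise its endpoint is not thick, and so meets an arc with length in $[L_0,L_1]$ by Lemma~\ref{lem:inherit}. By Lemma~\ref{lem:arcs}, there are $O(\rk B)$ orbits of such arcs. So $O(\rk B)$ edges leave $Q$.

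Choose a directed cycle through each edge of $\G\backslash\D$, and add these cycles. This gives positive integer weights on the edges, with equal incoming and outgoing weight at each vertex. Lift the weights to the cover $B\backslash\D$. As $Q$ is finite, the weight entering $Q$ equals the weight leaving it. So $O(\rk B)$ edges enter $Q$.
\end{proof}

\section{Tameness of finitely generated subgroups}

Fix a noncyclic finitely generated subgroup $H\le\G$, and put $K=H\cap\F\ne1$. Choose $h\in H$ such that $\pi(h)$ generates $\pi(H)$, taking $h=1$ if $H\le\F$. Choose a finitely generated $A\le K$ with $H=\langle A,h\rangle$, and define
\[ I_n=\{h^i:|i|\le n\},\qquad K_n=\langle gAg^{-1}:g\in I_n\rangle. \]
The groups $K_n$ exhaust $K$, and distinct elements of $I_n$ have distinct images under $\pi$. For fixed $r$ and all large $n$,
\begin{equation}\label{eq:folner}
gK_rg^{-1}\le K_n\ \text{ for }g\in I_{n-r},\qquad \rk K_n\le2\,|I_{n-r}|\rk A.
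\end{equation}

Let $S\subseteq\partial\F$ be the closure of $\bigcup_n\partial K_n$. It is the closure of the set of fixed points of nontrivial elements of $K$, so it is $H$-invariant. Hence $\iota(S)=\Lim(H)$. An edge lies in $T(S)$ exactly when $S$ meets both of the clopen sets that the edge determines. So $T(S)$ is the increasing union of the forests $T(\partial K_n)$. Let $U$ be the set of vertices of $H\backslash\D$ that are thick for $S$.

\subsection{The thick part is narrow}

\begin{defi}
A set $V$ of vertices of a graph is \emph{narrow} if there is a constant $C$ such that every finite subset of $V$ lies in a finite set $Q\subseteq V$ with $|\cut Q|\le C$.
\end{defi}

Note that $|\cut V|\le C$ for such a set.

\begin{prop}\label{prop:narrow}\leavevmode
\begin{enumerate}
\item For each $\ell\ge L_0$, there are finitely many $H$-orbits of arcs of length $\ell$ in $T(S)$.
\item The set $U$ is narrow.
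\end{enumerate}
\end{prop}

\begin{proof}
(1) Take $k$ such arcs in distinct $H$-orbits. They are all arcs of $T(\partial K_r)$ for some $r$. Let $\alpha$ be one of them and let $g\in I_{n-r}$. Then $g\alpha$ is an arc for both $\partial(gK_rg^{-1})$ and $S$, and hence for the intermediate set $\partial K_n$. These $k|I_{n-r}|$ arcs lie in distinct $K_n$-orbits, since $K_n\le H$ preserves levels. Lemma~\ref{lem:arcs} and \eqref{eq:folner} give $k\le12m\rk A$.

(2) Let $U_0\subseteq U$ be finite. Choose a segment representing each element of $U_0$, and choose $r$ so that they are all thick for $\partial K_r$. For large $n$, their translates by $I_{n-r}$ are thick for $\partial K_n$. Choose $N$ so that all these translates have level in $[-N,N]$.

For a vertex $v$ of $H\backslash\D$, let $u(v)$ be the number of points of $Q(K_n,N)$ above $v$ in the cover $K_n\backslash\D\to H\backslash\D$. Then $u$ has finite support contained in $U$, and $u\ge|I_{n-r}|$ on $U_0$. The lifts of an edge $e$ match up the fibres over its endpoints $e^\pm$. So $|u(e^+)-u(e^-)|$ is at most the number of lifts of $e$ in $\cut Q(K_n,N)$. By Proposition~\ref{prop:flux} and \eqref{eq:folner},
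\[ \sum_{k\ge1}|\cut\{u\ge k\}|=\sum_e|u(e^+)-u(e^-)|\le2C_0|I_{n-r}|\rk A. \]
Hence some set $\{u\ge k\}$ with $1\le k\le|I_{n-r}|$ has a cut of size at most $2C_0\rk A$. This set contains $U_0$.
\end{proof}

\subsection{The hull is thick at infinity}

\begin{prop}\label{prop:hull}
There is a constant $R$ such that every vertex of $\Hull(H)$ lies within $d_\G$-distance $R$ of $H$, or of a segment in $\D$ that is thick for $S$.
\end{prop}

\begin{proof}
Suppose that $g_n\in\Hull(H)$ are vertices whose distances from $H$ and from all such segments tend to infinity. Pass to a subsequence so that $g_n^{-1}S$ converges to a closed set $S_\infty$. Then $g_n^{-1}\Lim(H)$ converges to $\iota(S_\infty)$. This set has at least two points, because $1\in g_n^{-1}\Hull(H)$. It is connected by Lemma~\ref{lem:connected}. So $S_\infty$ is infinite.

On any finite part of $T$, the forests $T(g_n^{-1}S)$ eventually agree with $T(S_\infty)$. If $\alpha$ is an arc of $T(S_\infty)$, then $g_n\alpha$ is an arc of $T(S)$ for large $n$, and its distance from $H$ tends to infinity. By Proposition~\ref{prop:narrow}(1), every arc of $T(S_\infty)$ is therefore shorter than $L_0$.

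The tree $T_0(S_\infty)$ is locally finite and has infinitely many ends. So it has two branch points at distance at least $L$, and any segment of length $L$ between them is thick. Give this segment a sign. By Lemma~\ref{lem:inherit}, all its iterated successors are thick for $S_\infty$. One of them, say $\tau$, lies in $\D$. For large $n$, the segment $g_n\tau$ is thick for $S$ and lies at bounded distance from $g_n$. This is a contradiction.
\end{proof}

\subsection{Narrow ends are periodic}

The next statement does not involve free-by-cyclic groups. Its proof uses the coarse connectedness of minimal cuts, due to Babson--Benjamini \cite{BB}, in the form given by Tim\'ar \cite{Tim}.

\begin{prop}\label{prop:periodic}
Let a finitely presented group $M$ act freely and cocompactly on a connected, locally finite graph $\Delta$. Let $J\le M$ be finitely generated, and let $V$ be a narrow set of vertices of $Y=J\backslash\Delta$. After removing a finite set, $V$ is a disjoint union of finitely many sets $O$ of the following form. There are a finitely generated subgroup $B\le J$, an element $s\in M$, and a nonempty finite set $Z$ of vertices of $\Delta$ such that:
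\begin{enumerate}
\item the map $(n,z)\mapsto Js^nz$ is a bijection from $\Z_{\ge0}\times Z$ to $O$;
\item $sBs^{-1}\le B$, and every neighbour of $sZ$ lies in $\bigcup_{n\ge0}Bs^nZ$; and
\item $\langle B,s\rangle$ has finite index in $M$.
\end{enumerate}
\end{prop}

\begin{proof}
We identify a set of vertices with the subgraph it spans. Let $C$ be the narrowness constant. As $J$ is finitely generated, there is a finite connected set $Q_0\subseteq Y$ with connected preimage in $\Delta$. We may assume that $Q_0$ contains the endpoints of the edges in $\cut V$. Then each of the finitely many components of $Y\setminus Q_0$ lies in $V$ or misses $V$.

At most $C$ infinite components lie in $V$, since a finite subset of $V$ that meets them all has a cut edge in each. Enlarge $Q_0$ to maximise their number. Each of them then has exactly one end. Fix one and call it $O_0$.

\emph{Step 1: nested cuts.} Let $Q_1$ be a finite connected set containing $Q_0$ and its neighbours. Choose a finite set $Q$ with $Q_1\cap V\subseteq Q\subseteq V$ and $|\cut Q|\le C$. Let $O'$ be the infinite component of $O_0\setminus Q$, so that $\cut O'\subseteq\cut Q$. Add to $O'$ all components of $Y\setminus O'$ except the one containing $Q_1$. This gives a connected cofinite subset of $O_0$ that misses $Q_1$, has connected complement in $Y$, and has a cut of size at most $C$.

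Repeating this with larger and larger $Q_1$ gives such sets $O_1\supsetneq O_2\supsetneq\cdots$, where $O_i$ contains all neighbours of $O_{i+1}$. Choose nested components $E_1\supseteq E_2\supseteq\cdots$ of their preimages in $\Delta$, and let $B_i$ be the stabiliser of $E_i$ in $J$. Then $B_{i+1}\le B_i$ and $B_i\backslash E_i=O_i$. The preimage of $Y\setminus O_i$ is connected, so $\Delta\setminus E_i$ is connected too.

\emph{Step 2: finitely many shapes.} As $M$ is finitely presented, $H_1(\Delta;\Z/2)$ is generated by the cycles of length at most some $\rho$. Call two edges \emph{close} if they lie on such a cycle. We claim that $\cut E_i$ is connected under closeness. Otherwise it splits into nonempty sets $c$ and $c'$ such that no short cycle meets both. Then every short cycle, and hence every cycle, crosses $c$ an even number of times. But $E_i$ and its complement are connected, so some cycle crosses $c$ once and $c'$ once.

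The group $B_i$ acts freely on $\cut E_i$ with at most $C$ orbits. So there is a set $c_i$ of orbit representatives that is connected under closeness, and $B_i$ is generated by those of its elements that move an edge of $c_i$ close to $c_i$. The diameter of $c_i$ is bounded independently of $i$. Up to the action of $M$, there are therefore finitely many pairs $(c_i,B_i)$. Such a pair determines $\cut E_i=B_ic_i$, and hence determines $E_i$ up to complementation. So there are $i<j$ and $s\in M$ with
\[ sE_i=E_j\qquad\text{and}\qquad sB_is^{-1}=B_j\le B_i. \]

\emph{Step 3: periodicity.} Put $O=O_i$, $E=E_i$ and $B=B_i$. Let $Z\subseteq E$ represent the vertices of the finite set $O\setminus O_j$. The element $s$ induces a bijection $\bar s\colon O\to O_j$. All neighbours of $sE$ lie in $E$. So, by induction, the ball of radius $n$ about any vertex of $s^nE$ lies in $E$. It follows that $\bigcap_n\bar s^n(O)$ is empty, and $O$ is the disjoint union of the sets $\bar s^n(O\setminus O_j)$. This proves (1). It also gives $E=\bigcup_{n\ge0}Bs^nZ$, and hence (2). Finally, $s^{-n}E$ contains the ball of radius $n$ about any vertex of $E$. So every vertex of $\Delta$ lies in $\langle B,s\rangle Z$, which proves (3).
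\end{proof}

\subsection{Degenerate ends lie in minimal supports}

\begin{theo}\label{thm:tame}
Let $\G$ be a hyperbolic free-by-cyclic group and $H\le\G$ an infinite finitely generated subgroup. There are degenerate pairs $(B_1,s_1),\dots,(B_k,s_k)$ for $H$, with $k\ge0$, such that $\Hull(H)$ is at finite Hausdorff distance from
\[ H\cup\bigcup_{i=1}^k\bigcup_{n\ge0}Hs_i^n. \]
Moreover, each $\langle B_i,s_i\rangle$ is a finite index subgroup of a minimal support.
\end{theo}

\begin{proof}
Cyclic subgroups are quasiconvex, so assume that $H$ is not cyclic. Each component of $H\backslash\D$ has the form $(H\cap M)\backslash\Delta$, where $\Delta$ is a component of $\D$ with stabiliser $M$. By Lemma~\ref{lem:stab}, $M$ is a sub-mapping torus. There are finitely many $\G$-orbits of components of $\D$. So $H\backslash\D$ has finitely many finite components, by Proposition~\ref{prop:intersect}(2). Since $U$ is narrow, it meets only finitely many infinite components.

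By Proposition~\ref{prop:intersect}(1), we may apply Proposition~\ref{prop:periodic} to the part of $U$ in each of these components, with $J=H\cap M$. We obtain finitely many pairs $(B,s)$ such that every thick segment in $\D$ lies at uniformly bounded distance from $H$ or from one of the cosets $Hs^n$, $n\ge0$. No positive power of $s$ lies in $H$, by part (1) of that proposition. The group $B$ is infinite, by part (3). So these pairs are degenerate. The first assertion now follows from Proposition~\ref{prop:hull} and Lemma~\ref{lem:pair}.

It remains to improve each pair $(B,s)$. The group $\langle B,s\rangle$ is a sub-mapping torus, so by Lemma~\ref{lem:contains} it contains a finite index subgroup $M_0$ of a minimal support. There is a homomorphism $\omega\colon\langle B,s\rangle\to\Z$ with $\omega(s)=1$ and kernel $\bigcup_{n\ge0}s^{-n}Bs^n$. If $\omega(M_0)=0$, then $s^nM_0s^{-n}\le B$ for all large $n$. The distinct cosets $Hs^n$ would then be fixed by $M_0$, contradicting Proposition~\ref{prop:intersect}(2).

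Choose $s_0\in M_0$ such that $q=\omega(s_0)$ is positive and generates $\omega(M_0)$. After conjugating $M_0$ by a power of $s$, we have $s_0\in Bs^q$. Then $s_0^n\in Bs^{qn}$ for $n\ge0$. Consequently $s_0Bs_0^{-1}\le B$ and $\ker\omega=\bigcup_{n\ge0}s_0^{-n}Bs_0^n$. The group $B_0=B\cap M_0$ is finitely generated by Proposition~\ref{prop:intersect}(1), and $M_0=\langle B_0,s_0\rangle$. Since $Hs_0^n=Hs^{qn}$, the pair $(B_0,s_0)$ is degenerate and can replace $(B,s)$.
\end{proof}

\begin{coro}\label{cor:qc}
Let $\Gamma$ be a hyperbolic group with a finite index subgroup $\Gamma_0$ that is an extension of a free group, of any rank, by $\Z$. A finitely generated subgroup $H\le\Gamma$ is quasiconvex if and only if it has no degenerate pair.
\end{coro}

\begin{proof}
One direction is Lemma~\ref{lem:pair}. Suppose that $H$ is not quasiconvex. Linton \cite{Lin2} proved that a finitely generated hyperbolic free-by-$\Z$ group, such as $\Gamma_0$, embeds quasiconvexly in a hyperbolic free-by-cyclic group $\G$ with finitely generated fibre. The subgroup $H_0=H\cap\Gamma_0$ is not quasiconvex in $\G$. So Theorem~\ref{thm:tame} provides a degenerate pair $(B,s)$ for $H_0$ in $\G$. By Lemma~\ref{lem:pair}, the points $s^n$ stay close to $\Hull(H_0)$, and hence to $\Gamma_0$. So $s^q\in\Gamma_0$ for some $q\ge1$, and $(B,s^q)$ is a degenerate pair for $H$.
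\end{proof}

\section{Existence of Cannon--Thurston maps}

\subsection{Irreducible monodromy}

\begin{prop}\label{prop:CTirred}
If $\phi$ is irreducible, then every finitely generated $H\le\G$ has a Cannon--Thurston map.
\end{prop}

\begin{proof}
We may assume that $H$ is not quasiconvex. Then it has infinite index, and is locally quasiconvex by (P4).

\emph{Step 1: the ends.} Take the pairs $(B_i,s_i)$ from Theorem~\ref{thm:tame}. By (P4), there are finite sets $\Theta_i$ with $\G=\langle B_i,s_i\rangle\Theta_i$. Let $V$ be the set of vertices $Hs_i^n\theta$ of the Schreier graph $H\backslash\G$, where $n\ge0$ and $\theta\in\Theta_i$. For $\theta\in\Theta_i$ and a generator $x$ of $\G$ or its inverse, write $\theta x=s_i^{-p}bs_i^q\theta'$ with $p,q\ge0$, $b\in B_i$ and $\theta'\in\Theta_i$. Then
\[ Hs_i^n\theta x=Hs_i^{n-p+q}\theta'\qquad\text{for }n\ge p. \]
So the finite subsets of $V$ given by $n\le N$ have cuts of bounded size, and $V$ is narrow.

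Apply Proposition~\ref{prop:periodic} to $V$, with $M=\G$, $J=H$ and $\Delta$ the Cayley graph. Discard the old pairs and write $(B_i,s_i,Z_i)$ for the resulting triples. The cosets $Hs_i^nz$, for all $i$, all $n\ge0$ and all $z\in Z_i$, are pairwise distinct. They make up all but finitely many vertices of $V$. In particular, their union is at finite Hausdorff distance from $\Hull(H)$, and so is quasiconvex.

\emph{Step 2: a tree of spaces.} Define a graph $X$ as follows. Start with a Cayley graph of $H$. Add vertices $(g,i,n)$ for $g\in H$ and $n\ge1$, and write $(g,i,0)$ for $g$. For $n\ge1$, join $(g,i,n)$ to $(g,i,n-1)$. Also join it to $(gs_i^nbs_i^{-n},i,n)$ for each $b$ in a fixed finite generating set of $B_i$.

For fixed $i$ and $n\ge1$, the vertices $(g,i,n)$ span a disjoint union of copies of the Cayley graph of $B_i$. Each copy is attached to exactly one copy with index $n-1$, or to $H$ if $n=1$. The attaching map is a translate of $b\mapsto s_ibs_i^{-1}$. Since $H$ is locally quasiconvex, the groups $B_i$ are hyperbolic and these maps are uniform quasi-isometric embeddings. So $X$ is a tree of hyperbolic graphs with $H$ as a vertex space.

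The map $\alpha\colon X\to\G$ given by $\alpha(g,i,n)=gs_i^n$ is Lipschitz. On each vertex space it is a translate of the inclusion of $H$ or of some $B_i$. Hence the vertex spaces are uniformly properly embedded in $X$.

\emph{Step 3: $\alpha$ is a quasi-isometric embedding.} Let $W$ be a bounded neighbourhood of $\Hull(H)$ that contains the cosets $Hs_i^nz$, all geodesics between points of $\alpha(X)$, and all geodesics from $gs_i^n$ to $gs_i^nz$. Since $\cut V$ is finite, the vertex set of $W$ consists of the cosets $Hs_i^nz$ and finitely many further cosets $Hw$. Define an $H$-equivariant map $\beta$ from this set to $X$ by
\[ \beta(gs_i^nz)=(g,i,n),\qquad \beta(gw)=g. \]

All but finitely many $H$-orbits of edges of $W$ have an endpoint of the form $gs_i^{n+1}z$ with $n\ge0$. By Proposition~\ref{prop:periodic}(2), each neighbour of such a vertex has the form
\[ g\,(s_i^nbs_i^{-n})\,s_i^{n+q}z', \]
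where $b\in B_i$, $q\ge0$ and $z'\in Z_i$ come from a finite list. So $\beta$ sends adjacent vertices of $W$ to points at bounded distance in $X$. It follows that $\beta\alpha$ is at bounded distance from the identity. Applying $\beta$ along a geodesic from $\alpha(x)$ to $\alpha(y)$ now bounds $d_X(x,y)$ by an affine function of $d_\G(\alpha(x),\alpha(y))$.

Thus $X$ is hyperbolic and $\alpha$ extends continuously to $\partial X$. By Theorem~\ref{thm:mitra}, the inclusion $H\to X$ also extends. The composition is the required map.
\end{proof}

\subsection{Passing across cyclic splittings}\label{sec:cyclic}

If a hyperbolic group acts cocompactly on a tree with cyclic edge stabilisers, then its vertex stabilisers are quasiconvex \cite[Proposition~1.2]{Bow}.

\begin{prop}\label{prop:CTsplit}
Suppose that $\G$ acts cocompactly and without inversions on a tree $\mathcal T$, with infinite cyclic edge stabilisers. Suppose that, for each vertex $v$, every finitely generated subgroup of $\G_v$ has a Cannon--Thurston map to $\partial\G_v$. Then every finitely generated $H\le\G$ has a Cannon--Thurston map.
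\end{prop}

\begin{proof}
We may assume that $H$ fixes no vertex. Then it acts cocompactly on its minimal subtree $\mathcal T_H$. For each vertex $v$ of $\mathcal T_H$, the stabiliser $H_v$ is quasiconvex in $H$, and by hypothesis it has a Cannon--Thurston map $\iota_v\colon\partial H_v\to\partial\G_v\subseteq\partial\G$.

Fix a vertex $v_0\in\mathcal T_H$. For an edge $e$ of $\mathcal T$, let $\G(e)$ be the set of $g\in\G$ such that $e$ separates $gv_0$ from $v_0$. Call $\cut\G(e)$ the \emph{wall} of $e$. It consists of the edges $\{g,g'\}$ of the Cayley graph with $e\subseteq[gv_0,g'v_0]$. So the cyclic group $\G_e$ acts cocompactly on it, there are finitely many orbits of walls, and each edge of the Cayley graph lies in finitely many walls. The walls, and therefore the sets $\G(e)$, are thus uniformly quasiconvex. Only finitely many of these sets meet any given ball, since none contains $1$. Hence their diameters in $\overline\G$ tend to zero. In the same way, the sets $H(e)=H\cap\G(e)$ for $e\subseteq\mathcal T_H$ have diameters tending to zero in $\overline H$.

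Fix $\xi\in\partial H$. Let $x_n\in H$ converge to $\xi$ in $\overline H$ and to $z$ in $\overline\G$. After passing to a subsequence, the paths $[v_0,x_nv_0]$ behave in one of three ways.

\emph{They all end at one vertex $v$.} Then the $x_n$ lie at bounded distance from $H_v$. So $\xi\in\partial H_v$ and $z=\iota_v(\xi)$.

\emph{They all pass through one vertex $v$, and leave it along distinct edges $e_n$.} Choose $y_n\in H(e_n)$ on the wall of $e_n$ in $H$. Since $x_n\in H(e_n)\subseteq\G(e_n)$, the sequence $y_n$ also converges to $\xi$ and to $z$. There are finitely many $H_v$-orbits of edges of $\mathcal T_H$ at $v$, so the $y_n$ lie at bounded distance from $H_v$. Again $z=\iota_v(\xi)$.

\emph{They converge to a ray $e_1e_2\cdots$.} Then $z$ is the unique point in the closures of all the $\G(e_k)$, so the ray determines $z$. We claim that $\xi$ determines the ray. If another sequence converging to $\xi$ gave a different ray, then for large $k$ the point $\xi$ would be a limit of both $H(e_k)$ and its complement. It would then be a limit point of the wall of $e_k$ in $H$, and so be fixed by a nontrivial element of $H_{e_k}$. The stabiliser of $\xi$ in $H$ is cyclic, so the groups $\G_{e_k}$ would be commensurable for large $k$. Their walls in $\G$ would be uniformly quasiconvex sets with the same two limit points. Infinitely many walls would then meet one ball, which is impossible.

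Hence $C(\xi)$ contains at most one point for each vertex of $\mathcal T_H$, and at most one further point. It is countable, and Lemma~\ref{lem:cluster} applies.
\end{proof}

\begin{theo}\label{thm:CT}
Let $\G$ be a hyperbolic free-by-cyclic group of depth one. Then every finitely generated subgroup of $\G$ has a Cannon--Thurston map.
\end{theo}

\begin{proof}
We induct on the rank of $\F$. If $\phi$ preserves no free splitting, then it is irreducible by Proposition~\ref{prop:depthone}, and Proposition~\ref{prop:CTirred} applies.

Otherwise the action of $\F$ on an invariant free splitting extends to $\G$, and we subdivide to remove inversions. Edge stabilisers are infinite cyclic. Each vertex stabiliser is either cyclic or the mapping torus of the first return map of $\phi$ on a proper free factor. In the latter case it is quasiconvex, hence hyperbolic. Its attracting laminations are the attracting laminations of $\phi$ carried by that factor, with the same nesting, so it has depth one. By induction, the hypothesis of Proposition~\ref{prop:CTsplit} holds.
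\end{proof}

\appendix

\section{Intersections with sub-mapping tori}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:intersect}]
Put $P=M\cap\F$ and write $\pi(M)=q\Z$ with $q\ge1$. If $H\le\F$, then $H\cap M=H\cap P$ is finitely generated by (P5), and $M$ has no finite orbit on $H\backslash\G$. So assume $\pi(H)=p\Z$ with $p\ge1$.

The group $H$ is finitely presented by (P1). By a theorem of Bieri--Strebel \cite[Theorem~A]{BS}, it is an HNN extension whose vertex group $A$ and edge group $E$ are finitely generated subgroups of $H\cap\F$, and whose stable letter $h$ has $\pi(h)=p$. Let $\mathcal F$ be the $\G$-graph with vertex set $\G/A$ and edge set $\G/E$, in which $gE$ joins $gA$ to $ghA$. It is a forest whose components are copies of the Bass--Serre tree of $H$. Give the vertex $gA$ height $\pi(g)$. The group $\F$ acts transitively on the vertices of each height, and on the edges that rise from each height.

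The component of $M\backslash\mathcal F$ indexed by a double coset $MgH$ underlies a graph of groups decomposition of $M\cap gHg^{-1}$. Its vertex groups have the form $P\cap xAx^{-1}$ with $x\in\G$. Every $M$-orbit of vertices has a representative with height in $[0,q)$. So, by (P5), the vertex groups are finitely generated, and only finitely many vertices of the whole graph $M\backslash\mathcal F$ have a nontrivial group. A finite orbit of $M$ on $H\backslash\G$ corresponds to a component whose group has finite index in $M$. That group is not free, so the component has a nontrivial vertex group. This proves (2).

For (1), it now suffices to show that each component of $M\backslash\mathcal F$ has finite first Betti number. For $n\ge1$, let $\mathcal F_n$ be the subforest spanned by the vertices with height in $[-n,n]$. The quotient $\F\backslash\mathcal F_n$ is a union of at most $p$ segments. So there are at most $p$ orbits under $\F$ of components of $\mathcal F_n$, and each component has a stabiliser $B\le\F$ of rank at most $(2n+1)\rk A$. The corresponding components of $P\backslash\mathcal F_n$ are indexed by the double cosets $PxB$ in $\F$, and have first Betti number at most $\rk(P\cap xBx^{-1})$. By (P5), there is a constant $c$, independent of $n$, such that every finite subgraph of $P\backslash\mathcal F_n$ has Euler characteristic at least $-cn$.

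The cyclic group $M/P$ acts freely on $P\backslash\mathcal F$, with a generator shifting heights by $q$. Let $Y$ be a finite subgraph of $M\backslash\mathcal F$. Each cell of $Y$ has $2n/q+O(1)$ lifts to $P\backslash\mathcal F_n$. So the preimage of $Y$ there is a finite subgraph with Euler characteristic $(2n/q)\chi(Y)+O(1)$. Letting $n\to\infty$ gives $\chi(Y)\ge-cq/2$. This bounds the first Betti number of every component.
\end{proof}

\end{document}
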